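# On the Hasse principle for zero-cycles on Severi-Brauer fibrations of arbitrary index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to C$ be a Severi-Brauer fibration over a curve defined over a number field. When the index is squarefree, González-Avilés showed that the kernel of $CH_0(X/C)\to\prod_v CH_0(X_v/C_v)$ maps onto the Tate-Shafarevich group of the Néron-Severi torus of $X$. We remove the hypothesis on the index, compute this kernel exactly, and show that $CH_0(X/C)$ is finite. To do so we prove that the Rost invariant of $\mathbf{SL}_1(A)$ is injective for every central simple algebra $A$ over the function field of a curve over a number field or a $p$-adic field.

## 0. Introduction.

Let $C$ be a smooth, projective, geometrically integral curve over a number field $k$, let $K=k(C)$, and let $\pi:X\to C$ be a Severi-Brauer fibration whose generic fiber corresponds to a central simple $K$-algebra $A$. Write $CH_0(X/C)$ for the kernel of $\pi_*:CH_0(X)\to CH_0(C)$ and $T$ for the Néron-Severi torus of $X$. In 1981 Colliot-Thélène and Sansuc [5] predicted, for conic bundles over $\mathbb P^1_k$, an exact sequence

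$$0\to \text{Ш}^1(T)\to A_0(X)\to\bigoplus_v A_0(X_v)\to \operatorname{Hom}\big(H^1(k,\operatorname{NS}\overline X),\mathbb Q/\mathbb Z\big).\tag{1}$$

Salberger [27] established (1) in 1988. Exactness at the local term was carried over to curves of higher genus by Colliot-Thélène [4], Frossard [9] and van Hamel [12]. In 2012 Wittenberg [30] obtained it for every index; see [15] for more general fibrations.

Less is known about the group

$$\text{Ш}\,CH_0(X/C)=\operatorname{Ker}\Big[CH_0(X/C)\to\prod_v CH_0(X_v/C_v)\Big].$$

A conjecture of Bloch [3] would identify it with $\text{Ш}^1(T)$ for conic bundles, but Suresh [28] found a counterexample. For squarefree index, Frossard [8] proved that the group is finite. González-Avilés [11] then showed, again for squarefree index, that it is an extension of $\text{Ш}^1(T)$ by a group $\text{Ш}(\operatorname{Ker}\Phi)$, which he bounded but did not compute. These arguments depend on the Merkurjev-Suslin description of reduced norms, which is false for general algebras over general fields.

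In this paper we determine $\text{Ш}\,CH_0(X/C)$ for every index. Let $P_i$ ($i\in I$) be the closed points at which $A$ ramifies, $k_i$ their residue fields, $\chi_i\in H^1(k_i,\mathbb Q/\mathbb Z)$ the residues of $A$, and $L_i/k_i$ the corresponding cyclic extensions. For each place $v$ put $K_v=k_v(C)$, $A_v=A\otimes_KK_v$ and

$$N_v=k_v^*\cap\operatorname{Nrd}A_v^*\ \subset\ M_v=\{c\in k_v^*:\ c\text{ is a norm from }L_i\otimes k_v\text{ to }k_i\otimes k_v\text{ for all }i\}.$$

Let $\Xi$ (resp. $\Xi_0$) be the group of characters $\psi\in H^1(k,\mathbb Q/\mathbb Z)$ whose local component at every $v$ vanishes on $N_v$ (resp. $M_v$). Let $\Delta$ be the group generated by the characters $\operatorname{cor}_{k_i/k}\chi_i$. Then $\Delta\subset\Xi_0\subset\Xi$, and these groups are finite. Our main result is the following.

**Theorem 0.1.** *Let $X\to C$ be a Severi-Brauer fibration of arbitrary index over a number field, with characteristic map $\Phi$. Then $CH_0(X/C)$ is finite, so $CH_0(X)$ is finitely generated. There is an exact sequence*

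$$0\to\text{Ш}(\operatorname{Ker}\Phi)\to\text{Ш}\,CH_0(X/C)\to\text{Ш}^1(T)\to0,$$

*and its three terms are canonically dual to $\Xi/\Xi_0$, $\Xi/\Delta$ and $\Xi_0/\Delta$, respectively.*

Thus the equality predicted by Bloch holds exactly when $\Xi=\Xi_0$. Let $G$ be the Galois group of the smallest Galois extension of $k$ containing all the $L_i$.

**Corollary 0.2.** *Assume that, at each finite place $v$, either the Jacobian of $C$ has potentially good reduction or the decomposition groups of $v$ in $G$ are cyclic. Then $\text{Ш}\,CH_0(X/C)=\text{Ш}^1(T)$.*

**Corollary 0.3.** *The sequence (1) is exact for every Severi-Brauer fibration over $\mathbb P^1_k$.*

Unlike their counterparts in [11], these corollaries require no hypothesis at the real places. The main ingredients of the proof are two theorems on reduced norms.

**Theorem 0.4.** *Let $A$ be any central simple algebra over the function field $K$ of a curve over a number field. An element of $K^*$ which is a reduced norm from $A_v$ for every $v$ is a reduced norm from $A$.*

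**Theorem 0.5.** *Let $K$ be the function field of a curve over a number field or over a local field of characteristic $0$. For every central simple $K$-algebra $A$, the map*

$$K^*/\operatorname{Nrd}A^*\to H^3(K,\mathbb Q/\mathbb Z(2)),\qquad f\mapsto (f)\cup[A],$$

*is injective.*

For squarefree index, both theorems follow from results of Merkurjev-Suslin [22] and Kato [19]. Over $p$-adic fields, Theorem 0.5 was proved by Parimala, Preeti and Suresh [24] when the index is prime to $p$, and we use their result. Hu [16] anticipated the case of $p$-power index and proved partial results over complete discretely valued fields. As in [24], we argue by induction, passing to extensions from which $f$ is a norm. Over number fields these extensions come from Lemmas 2.1 and 2.3. The use there of strong approximation off a split place is in the spirit of [15] and [24].

## 1. Preliminaries.

All fields other than residue fields have characteristic $0$. For a field $F$, write $H^3(F)=H^3(F,\mathbb Q/\mathbb Z(2))$. For $\alpha\in\operatorname{Br}F$, let $\operatorname{Nrd}(\alpha)\subset F^*$ be the group of nonzero reduced norms of any algebra in the class $\alpha$. It is generated by the norms from the finite splitting fields of $\alpha$, and it is contained in

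$$\operatorname{Ro}(\alpha)=\{f\in F^*: f\cup\alpha=0\text{ in }H^3(F)\}.$$

The group $\operatorname{Nrd}(\alpha)$ is the intersection of the corresponding groups for the primary components of $\alpha$. If $\alpha$ is $\ell$-primary, membership can be tested over any finite extension of degree prime to $\ell$. So in proving that elements are reduced norms, we may assume that $\alpha$ is $\ell$-primary and $\mu_\ell\subset F$.

If $SK_1(A)=0$, the group $SL_2(A)$ of matrices of reduced norm $1$ is generated by the upper and lower elementary matrices (Dieudonné). We shall also use the following results.

**(MS)** [22]. One has $H^3(F,\mu_n^{\otimes2})=H^3(F)[n]$. If $\mu_\ell\subset F$, the symbols $(a,b)$ generate $(\operatorname{Br}F)[\ell]$. If $\beta$ has prime index, then $\operatorname{Ro}(\beta)=\operatorname{Nrd}(\beta)$.

**(K1)** [19, Theorem 0.8]. If $K$ is the function field of a curve over a number field, localization defines an injection $H^3(K)\to\bigoplus_vH^3(K_v)$.

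**(K2)** [19, Propositions 1.7 and 5.2]. Let $\mathcal X$ be a regular projective model, over the ring of integers, of a $p$-adic curve with function field $K$. Let $Y$ run over the integral curves on $\mathcal X$ and $P$ over its closed points. For every $n$, residues and local invariants define an exact sequence

$$0\to H^3(K)[n]\to\bigoplus_Y\operatorname{Br}(\kappa(Y))[n]\to\bigoplus_P\mathbb Z/n .$$

**Lemma 1.1.** *Assume that $\mu_\ell\subset F$ and that $\alpha\in\operatorname{Br}F$ is $\ell$-primary. Suppose that $L^*=\operatorname{Nrd}(\alpha_L)\operatorname{Nrd}(\beta)$ for every finite extension $L/F$ and every $\beta\in\operatorname{Br}L$ of index $\ell$. Then $\operatorname{Nrd}(\alpha)=F^*$.*

*Proof.* Let $\alpha$ have order $\ell^m>1$. By (MS), $\ell^{m-1}\alpha=\beta_1+\dots+\beta_s$ with each $\beta_i$ of index $\ell$; take $s$ minimal. We use induction on $(m,s)$, ordered lexicographically. This pair decreases over every finite splitting field $L$ of $\beta_1$, so $L^*=\operatorname{Nrd}(\alpha_L)$. Taking norms gives $\operatorname{Nrd}(\beta_1)\subset\operatorname{Nrd}(\alpha)$, and the hypothesis finishes the proof. ∎

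Now let $F=\kappa((t))$ with $\kappa$ of characteristic $0$. Write $\alpha=\alpha_0+(\chi,t)$, where $\alpha_0\in\operatorname{Br}\kappa$ and $\chi$ defines a cyclic extension $M/\kappa$. Let $d$ be the index of $\alpha_{0,M}$. The division algebra $D$ of $\alpha$ has a residue algebra $\overline D$ of class $\alpha_{0,M}$, and (see [29])

$$\operatorname{ord}\operatorname{Nrd}(\alpha)=d\,\mathbb Z;\qquad\text{a unit }u\text{ lies in }\operatorname{Nrd}(\alpha)\iff\bar u\in N_{M/\kappa}\operatorname{Nrd}(\alpha_{0,M}).\tag{2}$$

Such a unit is the reduced norm of a unit of any given maximal order.

**Lemma 1.2.**

(a) *If $\kappa$ is a number field, then $d$ is the least common multiple of its local analogues, and an element of $F^*$ which is a reduced norm over every $\kappa_w((t))$ lies in $\operatorname{Nrd}(\alpha)$.*

(b) *If $\kappa$ is a local field, then $SK_1(D)=0$.*

(c) *If $\kappa$ is $p$-adic, then $\operatorname{Ro}(\alpha)=\operatorname{Nrd}(\alpha)$.*

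*Proof.* (a) The first assertion is classical and reduces the second to a unit $u$. By Hasse's norm theorem, $\bar u=N_{M/\kappa}(m)$. Let $\sigma$ generate $\operatorname{Gal}(M/\kappa)$. By the local hypothesis, Hilbert's Theorem 90 and weak approximation, we may multiply $m$ by some $\sigma(c)/c$ to make it positive at the real places where $\alpha_{0,M}\ne0$. Then $m\in\operatorname{Nrd}(\alpha_{0,M})$ by the Hasse-Schilling theorem.

(b) If $\kappa$ is archimedean, $D$ has degree at most $2$. Otherwise $\overline D$ has surjective reduced norm and trivial $SK_1$. Let $a\in D$ have reduced norm $1$. Then $\operatorname{Nrd}\bar a=\sigma(m)/m$, with $m=\operatorname{Nrd}\bar c$ for some unit $c$. After multiplying $a$ by a commutator of $c$ and a uniformizer, we may assume $\operatorname{Nrd}\bar a=1$. After multiplying by further commutators, we may assume $\bar a=1$. Platonov's congruence theorem [29, Chapter 11] then shows that $a$ is a product of commutators.

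(c) Let $f\in\operatorname{Ro}(\alpha)$. Taking the residue over $M((t))$ gives $d\mid\operatorname{ord}f$, so we may assume that $f$ is a unit. Then $(\chi,\bar f)=0$, and (2) applies. ∎

**Lemma 1.3.** *A Brauer class of the function field of a curve over a local field is zero if it vanishes at almost all closed points.*

*Proof.* At a point of ramification the class has the form $\alpha_0+(\chi,t)$ with $\chi\ne0$, and by local class field theory it is nonzero at infinitely many nearby points. So the class is unramified. By continuity it vanishes at all closed points. It is therefore zero, by Lichtenbaum's duality theorem [20] or, over $\mathbb R$, by Witt's theorem. ∎

Now let $X\to C$ be a Severi-Brauer fibration over any field $k$, and let $\alpha=[A]$. For a closed point $P$, let $\widehat K_P$ be the completion of $K$ at $P$ and $d_P$ the integer in (2). Put

$$K^*_{\rm dn}=\{f\in K^*:\ d_P\mid\operatorname{ord}_Pf\text{ for all }P\}.$$

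The next formula goes back to [6] and [8]. We check that it holds for every index.

**Lemma 1.4.** $CH_0(X/C)=K^*_{\rm dn}/k^*\operatorname{Nrd}(\alpha)$.

*Proof.* Let $Y$ be the generic fiber of $X$, extended to $\widehat K_P$, and $D$ the corresponding division algebra. The boundary map $\partial:A_0(Y,K_1)\to CH_0(X_P)$ is onto, because each closed point of $X_P$ lies on a regular horizontal curve germ. By [23], $A_0(Y,K_1)=K_1(D)$. Hence every element of this group is represented by one pair $(y,a)$, where the residue field of $y$ is a maximal subfield of $D$ containing $a$.

We have $\deg\partial(y,a)=\operatorname{ord}_P\operatorname{Nrd}a$. If this is zero, then $a$ is a unit and $\partial(y,a)=0$. So the degree identifies $CH_0(X_P)$ with $d_P\mathbb Z$. The localization sequence now gives $CH_0(X)=(\bigoplus_Pd_P\mathbb Z)/\operatorname{div}\operatorname{Nrd}(\alpha)$, and the lemma follows. ∎

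Given $f\in K^*_{\rm dn}$, write $f$ at $P_i$ as a reduced norm times a unit $u_i$. By (2), the class of $\bar u_i$ in $k_i^*/NL_i^*$ is well defined. Up to sign, the residue of $f\cup\alpha$ is $(\chi_i,\bar u_i)$ at $P_i$, and it is zero at the other points of $C$. We obtain the *characteristic map*

$$\Phi:CH_0(X/C)\to H:=\operatorname{Coker}\Big[k^*\to\prod_ik_i^*/NL_i^*\Big].$$

If $k$ is a number field, then

$$\text{Ш}^1(T)=\text{Ш}(H):=\operatorname{Ker}\Big[H\to\prod_vH_v\Big].\tag{3}$$

This is [11, (4), (5) and Lemma 1.1]. Its proof uses only the birational invariance of $\text{Ш}^1(T)$ and the fact that the degenerate geometric fibers of an Artin model are reduced, with components permuted simply transitively by $\operatorname{Gal}(L_i/k_i)$. This fact holds for every index [2, 7].

## 2. The proofs.

We treat in turn reduced norms over number fields, reduced norms over $p$-adic fields, and zero-cycles.

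### Number fields.

Let $k$ be a number field and fix $\gamma\in\operatorname{Br}K$. A Brauer class is called *locally trivial* if it vanishes over every $K_v$. Let $Z_v$ be the set of closed points $x\in C_v$ such that the completion of $K_v$ at $x$ does not split $\gamma$. Inequalities "on $Z_v$" are meant pointwise, for the extension of $|\cdot|_v$.

By Tsen's theorem there is a finite Galois extension $E/k$ such that $KE$ splits $\gamma$. Let $q(t)$, of degree $m$, be the minimal polynomial of a primitive element of $E$ of norm $1$. By the lemmas of Krasner and Hensel, there are numbers $\varepsilon_v>0$, almost all equal to $1$, with the following property:

> if $k'/k_v$ is finite and $|q(\theta)|<\varepsilon_v$ for some $\theta\in k'$, then $E$ embeds in $k'$.

For $g\ne0$ in $K$ or $K_v$, put $q_g(t)=q(t)+(-1)^m(g-1)$. Since $q_g(0)=(-1)^mg$, the element $g$ is a product of norms from the fields defined by the irreducible factors of $q_g$.

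**Lemma 2.1.** *Let $g\in K_v^*$ satisfy $|g-1|<\varepsilon_v$ on $Z_v$. Then every irreducible factor of $q_g$ over $K_v$ defines a splitting field of $\gamma$. In particular, $g\in\operatorname{Nrd}(\gamma_{K_v})$.*

*Proof.* Let $y$ be a general closed point of the curve defined by such a factor, lying over $x\in C_v$. If $x\notin Z_v$, then $\gamma(y)=0$. If $x\in Z_v$, then $|q(t(y))|=|g(x)-1|<\varepsilon_v$. So $E$ embeds in the residue field of $y$, and again $\gamma(y)=0$. Now apply Lemma 1.3. ∎

Choose a closed point $\infty\in C$ at which $\gamma$ is unramified and whose residue field contains $E$. Put $U=C\setminus\{\infty\}$, $R=\mathcal O(U)$ and $R_v=R\otimes_kk_v$.

**Lemma 2.2.**

(a) *A function $g\in K_v$ without poles in $Z_v$ is bounded on $Z_v$. This applies to every $g\in R_v$.*

(b) *If $g\in K$ is regular (resp. zero) at the ramification points of $\gamma$, then $|g|\le1$ (resp. $|g|<1$) on $Z_v$ for almost all $v$.*

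(c) *Let $S$ be a sufficiently large finite set of places. Given $\eta>0$ and $y_v\in R_v$ for $v\in S$, there is $y\in R$ such that $|y-y_v|<\eta$ on $Z_v$ for $v\in S$, and $|y|\le1$ on $Z_v$ for $v\notin S$.*

*Proof.* (a) At a pole $x$ of $g$, the class $\gamma$ is split by an étale neighborhood of $x$ with the same residue field. By Hensel's lemma, all points close enough to $x$ lift to this neighborhood without extension of the residue field, so they are not in $Z_v$. Points at which $|g|$ is large are close to the poles.

(b) Over a ring of $S$-integers, $\gamma$ extends to the complement of the closure of its ramification points in a smooth projective model. The ring of integers of a local field has trivial Brauer group. So, for $v\notin S$, every point of $Z_v$ reduces into that closure. After enlarging $S$, the function $g$ is regular (resp. zero) along the closure.

(c) Take $S$ to contain the archimedean places and the places where (b) fails for one of a finite set of algebra generators of $R$. Write the $y_v$ as $k_v$-linear combinations of finitely many monomials in these generators. Choose $v_0\notin S$ totally split in $E$, so that $Z_{v_0}$ is empty. By strong approximation, the coefficients can be approximated at $S$ by elements of $k$ which are integral outside $S\cup\{v_0\}$. Now use (a). ∎

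In the next lemma the algebra $A$ need not be related to $\gamma$.

**Lemma 2.3.** *Let $f\in K^*$ be a reduced norm from $A_v$ for every $v$. Then there is $a\in GL_2(A)$ such that $g=\operatorname{Nrd}(a)/f$ satisfies $|g-1|<\varepsilon_v$ on $Z_v$ for every $v$.*

*Proof.* Choose an $R$-order $\Lambda_0\subset A$ and put $\Lambda=M_2(\Lambda_0)$. Let $\Sigma\subset U$ be a nonempty finite set which contains the ramification points of $\gamma$, and outside which $f$ is a unit and $\Lambda$ is Azumaya. Let $J\subset R$ be the ideal of $\Sigma$.

By Lemma 1.2(a), for each $P\in\Sigma$ there is $b_P\in GL_2(A\otimes\widehat K_P)$ of reduced norm $f$. Choose $N$ such that $b_P^{-1}J^N\widehat\Lambda_P\subset J\widehat\Lambda_P$ for all $P\in\Sigma$. Choose $a_0\in M_2(A)$ which is integral on $U\setminus\Sigma$ and lies in $b_P+J^N\widehat\Lambda_P$ for all $P\in\Sigma$. Let $e_1,\dots,e_r$ generate the $R$-module $J^N\Lambda$. Then

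$$\Theta(y_1,\dots,y_r)=f^{-1}\operatorname{Nrd}\Big(a_0+\sum_jy_je_j\Big)-1$$

is a polynomial with coefficients in $J$, as one checks at each point of $U$.

We claim that $\Theta$ has a zero $y_v\in R_v^r$ for every $v$. Choose $a'\in GL_2(A_v)$ of reduced norm $f$. Let $\Sigma'\subset U_v$ be a finite set which contains the points above $\Sigma$ and outside which $a'$ is integral. For $x\in\Sigma'$ we choose a matrix $b_x$ of reduced norm $f$ over the completion at $x$. If $x$ lies above $P\in\Sigma$, take $b_x=b_P$. Otherwise $f$ is a unit at $x$ and $\Lambda$ is maximal at $x$, so we can take $b_x$ integral.

By Lemma 1.2(b), each $a'^{-1}b_x$ is a product of elementary matrices. Inserting identity factors, we may assume that these products have the same shape for all $x\in\Sigma'$. Approximate their entries simultaneously by elements of $A_v$ which are integral on $U_v\setminus\Sigma'$. This yields $e\in SL_2(A_v)$, integral on $U_v\setminus\Sigma'$, such that $a'e$ is as close as we wish to $b_x$ at each $x\in\Sigma'$. Then $a'e\in a_0+J^N\Lambda\otimes k_v$ and $\operatorname{Nrd}(a'e)=f$, which proves the claim.

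Take $S$ so large that, for $v\notin S$, we have $\varepsilon_v=1$ and the coefficients of $\Theta$ have absolute value $<1$ on $Z_v$ (Lemma 2.2(b)). Use Lemma 2.2(c) to approximate the $y_v$, $v\in S$, by some $y\in R^r$. For $v\in S$, Lemma 2.2(a) gives $|\Theta(y)|<\varepsilon_v$ on $Z_v$ if the approximation is close enough. For $v\notin S$ the same bound follows from the ultrametric inequality. Put $a=a_0+\sum y_je_j$. It is invertible because $g=1+\Theta(y)\in1+J$. ∎

**Proposition 2.4.** *Let $\alpha,\gamma\in\operatorname{Br}K$ and let $f\in K^*$ lie in $\operatorname{Nrd}(\alpha_{K_v})$ for every $v$. Then, modulo $\operatorname{Nrd}(\alpha)$, $f$ is a product of norms from finite extensions $L/K$ over which $\gamma$ is locally trivial.*

*Proof.* Take $g$ as in Lemma 2.3 and use the fields defined by the irreducible factors of $q_g$. Lemma 2.1 shows that $\gamma$ is locally trivial over each of them. ∎

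**Theorem 2.5.** *Let $\alpha\in\operatorname{Br}K$ and let $f\in K^*$ lie in $\operatorname{Nrd}(\alpha_{K_v})$ for every $v$. Then $f\in\operatorname{Nrd}(\alpha)$.*

*Proof.* Assume first that $\alpha$ is locally trivial. We must show that $\operatorname{Nrd}(\alpha)=K^*$, and we may assume that $\alpha$ is $\ell$-primary and $\mu_\ell\subset k$. Let $\beta\in\operatorname{Br}K$ have index $\ell$. If $\beta_L$ is locally trivial, then $L^*=\operatorname{Ro}(\beta_L)=\operatorname{Nrd}(\beta_L)$ by (K1) and (MS). So Proposition 2.4 with $\gamma=\beta$ gives $K^*=\operatorname{Nrd}(\alpha)\operatorname{Nrd}(\beta)$. The same argument applies over every finite extension of $K$, and Lemma 1.1 settles this case.

In general, apply Proposition 2.4 with $\gamma=\alpha$. By the first case, each field $L$ which occurs satisfies $L^*=\operatorname{Nrd}(\alpha_L)$. Now take norms. ∎

This proves Theorem 0.4.

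### $p$-adic fields.

In Lemmas 2.6–2.9, the symbols $\operatorname{Br}$, $H^1$ and $H^3$ denote $p$-primary parts.

Let $F$ be a complete discretely valued field whose residue field $\kappa$ is a global or local field of characteristic $p$. Let $\varpi$ be a uniformizer and $U^1$ the group of principal units. A Brauer class is *tame* if an unramified extension splits it. The tame classes are those of the form $\tau=\tau_0+(\chi,\varpi)$. They form the divisible group $\operatorname{Br}\kappa\oplus H^1(\kappa,\mathbb Q/\mathbb Z)$, and $U^1\subset\operatorname{Nrd}(\tau)$ for each of them. Since $[\kappa:\kappa^p]=p$, two more results of Kato apply.

**(K3)** [18, Theorem 3], [19, §1]. The map $\tau_0\mapsto\varpi\cup\tau_0$ is an isomorphism $\operatorname{Br}\kappa\to H^3(F)$, independent of $\varpi$.

**(K4)** [17, Lemma 5, p. 337]. A class of order $p$ which is not tame has index $p$.

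The division algebra $D$ of a class as in (K4) has no unramified maximal subfield. So it has ramification index $p$ and residue field $\kappa^{1/p}$. It follows that

$$\operatorname{Nrd}:D^*\to F^*/U^1\quad\text{is surjective.}\tag{4}$$

Every maximal subfield $L\subset D$ is *wild*, by which we mean that $L/F$ has degree $p$ and is either totally ramified or has residue field $\kappa^{1/p}$. For wild $L/F$, (K3) identifies the restriction $H^3(F)\to H^3(L)$ with multiplication by $p$ on the divisible group $\operatorname{Br}\kappa$. Since $\operatorname{cor}\circ\operatorname{res}=p$, the corestriction $H^3(L)\to H^3(F)$ is injective.

The next lemma is due to Hu [16] when $\alpha$ is tame or of order $p$, and to Kato when $\kappa$ is local (see [16, §1]).

**Lemma 2.6.** *For every $\alpha\in\operatorname{Br}F$ we have $\operatorname{Ro}(\alpha)=\operatorname{Nrd}(\alpha)$.*

*Proof.* Let $p^j$ be the order of $\alpha$ modulo tame classes. The integer $j$ is unchanged by unramified extensions. By corestriction, it drops by at most $1$ in a wild extension.

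*Step 1: $U^1\cap\operatorname{Ro}(\alpha)\subset\operatorname{Nrd}(\alpha)$.* We use induction on $j$, the case $j=0$ being clear. Let $j\ge1$ and $f\in U^1\cap\operatorname{Ro}(\alpha)$. By divisibility, $p^{j-1}\alpha$ is the sum of a tame class and a class $\beta$ of order $p$ which is not tame. Then $f\cup\beta=0$. By (K4) and (MS), $f=N_{L/F}(g)$ for a wild splitting field $L$ of $\beta$. The element $g$ is a unit with $\bar g^p=1$, so it is a principal unit. Since corestriction is injective, $g\in\operatorname{Ro}(\alpha_L)$. As $j$ drops over $L$, induction gives $g\in\operatorname{Nrd}(\alpha_L)$.

*Step 2: if $p^j\alpha=0$, every $c\in F^*$ is congruent modulo $U^1$ to a norm from a splitting field $L$ of $\alpha$ which is a tower of $j$ wild extensions.* For $j=0$ there is nothing to prove. For $j\ge1$, apply (4) to $p^{j-1}\alpha$. Then $c$ is congruent to a norm from a wild extension splitting $p^{j-1}\alpha$. Over this extension the hypothesis holds with $j-1$ in place of $j$, and we conclude by induction.

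If $c$ is a uniformizer, the resulting $L/F$ is totally ramified, and $c\equiv N_{L/F}(\Pi)\equiv\Pi^{p^j}$ modulo principal units, for some uniformizer $\Pi$ of $L$.

*Step 3: the general case.* Write $\tau=p^j\alpha=\tau_0+(\chi,\varpi)$. Let $M/\kappa$ be the cyclic extension defined by $\chi$ and $d$ the order of $\tau_{0,M}$. Let $f\in\operatorname{Ro}(\alpha)$, so that $f\cup\tau=0$. Applying (K3) over the unramified extension with residue field $M$, we find $d\mid\operatorname{ord}f$.

We show that $\operatorname{Nrd}(\alpha)$ contains an element of valuation $d$. There is a separable extension $\kappa'/\kappa$ of degree $d$ such that $\kappa'M$ splits $\tau_0$. Indeed, at each of the finitely many places where $\tau_0\ne0$, choose a compositum of Artin-Schreier extensions which has degree $d$ and is linearly disjoint from the completion of $M$, and then approximate. Let $F'/F$ be unramified with residue field $\kappa'$. Then $\tau_{F'}=(\chi,\varpi')$ for some uniformizer $\varpi'$.

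Choose $\chi'$ with $p^j\chi'=\chi$, and apply Step 2 to $\alpha_{F'}-(\chi',\varpi')$ and $c=\varpi'$. We obtain a totally ramified extension $L/F'$ over which $\alpha=(\chi',\varpi')=(\chi,\Pi)$. Adjoining a suitable root of $\Pi$ gives a totally ramified splitting field of $\alpha_{F'}$. The norm to $F$ of one of its uniformizers has valuation $d$.

We may therefore assume that $f$ is a unit. Then $(\chi,\bar f)=0$ by (K3), so $\bar f$ is a norm from $M$. Reduced norms over $M$ are surjective. Hence, modulo $U^1$, $f$ is a product of norms from unramified extensions $F''$ which split $\tau$. Step 2 applies to $\alpha_{F''}$, and it gives $f\in U^1\operatorname{Nrd}(\alpha)$. Step 1 finishes the proof. ∎

The following fact is also contained in recent work of Matsukawa [21]. We give a short proof by Wang's method.

**Lemma 2.7.** *If $\kappa$ is a local field, then $SK_1(D)=0$ for every central division $F$-algebra $D$ of degree $p^m$.*

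*Proof.* Here $H^3(F)=\mathbb Q_p/\mathbb Z_p$. We first note that every class $\beta$ of order $p$ has index $p$ and satisfies $F^*\cup\beta\ne0$. For tame $\beta$ this is local class field theory. Otherwise, use (K4), and choose $\tau_0\in\operatorname{Br}\kappa$ of order $p$. By (4), some uniformizer $\varpi$ lies in $\operatorname{Nrd}(\beta+\tau_0)$, and then $\varpi\cup\beta=-\varpi\cup\tau_0\ne0$. Since this holds over all finite extensions of $F$, the class $\alpha=[D]$ has order $p^m$, and so does the group $F^*\cup\alpha$.

We use induction on $m$. Let $\operatorname{Nrd}a=1$. After an extension of degree prime to $p$, we may assume that $a$ lies in a maximal subfield containing a cyclic extension $L/F$ of degree $p$, with generator $\sigma$. Let $D'$ be the centralizer of $L$. Then $\operatorname{Nrd}_{D'}(a)=\sigma(c)/c$ for some $c\in L^*$.

The group $F^*\cup\alpha_L$ has order at least $p^{m-1}$, so it equals $H^3(L)[p^{m-1}]$, which contains $c\cup\alpha_L$. By Lemma 2.6 we may multiply $c$ by an element of $F^*$ and assume that $c=\operatorname{Nrd}_{D'}(e)$. Let $s\in D^*$ induce $\sigma$ on $L$. Then $a$ and $ses^{-1}e^{-1}$ have the same reduced norm in $D'$, and induction applies. ∎

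Now let $k$ be a $p$-adic field containing $\mu_p$ and let $K=k(C)$. By a *model* we mean a regular projective model of $K$ over the ring of integers of $k$. The next lemma is a case of Saito's theory [26]. We deduce it from (K2).

**Lemma 2.8.** *Let $\xi\in H^3(K)[p]$ have its residues supported on a strict normal crossings divisor of a model $\mathcal X$. Let $\Sigma$ be the finite set of closed points at which some residue has a nonzero local invariant. Then $\Sigma$ consists of crossing points, and $\xi$ vanishes over the fraction field of $\mathcal O^h_{\mathcal X,P}$ for every closed point $P\notin\Sigma$.*

*Proof.* The invariants at a point have sum zero, which gives the first assertion. For the same reason, blowing up a point outside $\Sigma$ produces an exceptional curve with zero residue.

If $\Sigma$ is empty, then $\xi=0$ by (K2). Otherwise, choose a monic polynomial of degree $p$ over the semilocal ring of $\Sigma\cup\{P\}$ whose reduction is irreducible at each point of $\Sigma$ and has a simple rational root at $P$. It defines an extension $K'/K$ which embeds in the fraction field of $\mathcal O_{\mathcal X,P}^h$. Choose a model $\mathcal X'\to\mathcal X$ of $K'$ which is finite and étale above a neighborhood of $\Sigma$.

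Let $Y'$ be a curve on $\mathcal X'$. If $Y'$ is contracted, its valuation restricts to that of an exceptional curve obtained by blowing up points not lying over $\Sigma$, so $\xi_{K'}$ has zero residue along $Y'$. If $Y'$ dominates a curve $Y\subset\mathcal X$, then $Y'\to Y$ is inert of degree $p$ at every point where the residue along $Y$ has a nonzero invariant. Again the residue along $Y'$ is zero. So $\xi_{K'}=0$ by (K2). ∎

**Lemma 2.9.** *Let $w$ be a real valuation of $K$ which extends that of $k$ and whose residue field is algebraic over $\mathbb F_p$. Let $F$ be the henselization of $K$ at $w$. Then $\operatorname{Ro}(\alpha)=\operatorname{Nrd}(\alpha)$ for every $\alpha\in\operatorname{Br}F$.*

*Proof.* The center $P$ of $w$ on any model is a closed point, and $\mathcal O_P^h\subset F$. Finite extensions of $F$ are fields of the same kind. After enlarging $K$ inside $F$, we may assume that any given classes in $H^3(F)$ come from $K$. By Abhyankar's inequality, the value group $\Gamma$ has rational rank $1$ or $2$.

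*Rational rank 1.* Let $\xi\in H^3(K)[p]$ and choose a model as in Lemma 2.8. Suppose that $P$ is a crossing point, with local equation $xy=0$. Since $w(x)/w(y)\in\mathbb Q$, Euclid's algorithm shows that after finitely many blow-ups the center is no longer a crossing point. By Lemma 2.8, $\xi_F=0$. So $H^3$ vanishes for $F$ and for all its finite extensions. Now (MS) and Lemma 1.1 give $\operatorname{Nrd}(\alpha)=F^*$.

*Rational rank 2.* Choose a model on which two functions with rationally independent values are monomials, up to units, in regular parameters $x,y$ at $P$. Then $w(x)$ and $w(y)$ are independent. For every $N$, each $b\in\mathcal O_P$ satisfies

$$b\equiv\sum_{i+j<N}c_{ij}^p\,x^iy^j\pmod{\mathfrak m_P^N},\tag{5}$$

where each $c_{ij}$ is a unit or zero. The nonzero terms have distinct values. So $\Gamma=\mathbb Zw(x)\oplus\mathbb Zw(y)$, and the residue field of $w$ is finite. We prove two facts.

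(i) *$H^3(F)[p]$ has order $p$, and corestriction to $H^3(F)$ from any finite extension is injective.*

On a suitable model, the invariants at $P$ of two given classes have the form $(c,-c)$. By Lemma 2.8, a nontrivial linear combination of the two classes vanishes over $F$. So the order is at most $p$. Let $\chi$ be the unramified character of order $p$. The reduced norms of $(\chi,x)$ have values in $p\Gamma+\mathbb Zw(x)$, so $y\cup(\chi,x)\ne0$ by (MS). Finally, $\operatorname{cd}_pF\le3$, so corestriction is surjective on $H^3(\,\cdot\,,\mu_p^{\otimes2})$. It is then bijective on these groups of order $p$, and (i) follows.

(ii) *If $w(z)$ and $w(h)$ generate $\Gamma/p\Gamma$, then $(\operatorname{Br}F)[p]=B$, where $B=(z,F^*)+(h,F^*)$.*

This is a variant of the filtration arguments in [17] and [25]. Put $Q=\langle z,h\rangle F^{*p}$, so that $F^*=Q\,U^1$. For $\rho<1$, let $V_\rho$ be generated by the symbols $(1+a,b)$ with $|a|\le\rho$. Every class of order $p$ lies in some $B+V_\rho$, and $V_\rho=0$ for small $\rho$. Choose $x',y'\in Q$ and $0<\theta<1$ with $|x/x'-1|\le\theta$ and $|y/y'-1|\le\theta$. It suffices to show that

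$$V_\rho\subset B+V_{\rho\max(\rho,\theta)}.$$

Consider a generator $(1+a,b)$ with $a\ne0$. Since $F^*=K^*F^{*p}$, we may assume that $b\in\mathcal O_P$. By (5) we can write $b=b_0+b_1+\dots+b_s$, with $|b_0|\le\theta|b|$, and with $b_i\in Q$ and $|b_i|\le|b|$ for $i\ge1$. Put $c=-a/b$. Then $1+a=(1+a')\prod_i(1-cb_i)$ with $|a'|\le\rho^2$. The Steinberg relation gives

$$(1+a,b)=-(1+a,c)=-(1+a',c)+\sum_i(1-cb_i,\,b_i),$$

where the term $i=0$ is omitted if $b_0=0$. The terms with $i\ge1$ lie in $B$. The other two lie in $V_{\rho^2}$ and $V_{\theta\rho}$. This proves (ii).

Call $f\in F^*$ *good* if it is a norm from $F(\sqrt[p]z)$ for some $z$ with $w(z)\notin p\Gamma$. We claim that $\operatorname{Ro}(\alpha)$ is generated by its good elements. Let $f\in\operatorname{Ro}(\alpha)$. If $w(f)\notin p\Gamma$, take $z=-f$. Otherwise $f=c^p(1+u)$ with $|u|<1$. Since $\Gamma\setminus p\Gamma$ is dense in $\mathbb R$, there are infinitely many $b_i$ with distinct values outside $p\Gamma$ and with $|u|<|b_i|<1$. By (i), $\operatorname{Ro}(\alpha)$ has finite index in $F^*$. So $f_1=(1+b_i)/(1+b_j)$ lies in $\operatorname{Ro}(\alpha)$ for some $i\ne j$. Both $f_1$ and $ff_1/c^p$ have the form $1-z$ with $w(z)\notin p\Gamma$. Hence $f_1$ and $ff_1$ are good, which proves the claim.

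Let $\alpha$ have order $p^m>1$, and put $\beta=p^{m-1}\alpha$. Let $f\in\operatorname{Ro}(\alpha)$ be good, say $f=N_{L/F}(g)$ with $L=F(\sqrt[p]z)$. By (i), $g\in\operatorname{Ro}(\alpha_L)\subset\operatorname{Ro}(\beta_L)$. By (ii), $\beta_L$ is a symbol. So by (MS), $g=N_{L'/L}(g')$ for some field $L'$ which splits $\beta$. By (i) again, $g'\in\operatorname{Ro}(\alpha_{L'})$. Induction on $m$ gives $g'\in\operatorname{Nrd}(\alpha_{L'})$, whence $f\in\operatorname{Nrd}(\alpha)$. ∎

**Theorem 2.10.** *Let $K$ be the function field of a curve over a local field $k$ of characteristic $0$. Then $\operatorname{Ro}(\alpha)=\operatorname{Nrd}(\alpha)$ for every $\alpha\in\operatorname{Br}K$.*

*Proof.* If $k$ is archimedean, $\alpha$ has index at most $2$ and (MS) applies. Let $k$ be $p$-adic. The case of index prime to $p$ is [24, Theorem 1.1]. So we may assume that $\alpha=[A]$ is $p$-primary and $\mu_p\subset k$. Let $f\in\operatorname{Ro}(\alpha)$.

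We use the fields of patching [13], attached to a model. These are the fraction field $F_P$ of the completed local ring at a closed point $P$, the field $F_U$ of an open subset $U$ of a component of the closed fiber, and the field $F_\wp$ of a branch $\wp$. By Lemma 2.6, $f$ is a reduced norm over the completion of $K$ along each component. By [13, Proposition 5.8], it is then a reduced norm over $F_U$ for a dense open subset $U$ of each component. So on each model there are only finitely many *bad* points $P$, meaning those for which $f$ is not a reduced norm over $F_P$.

We show that some model has no bad point, by a limit argument as in [14]. Suppose not, and blow up all bad points repeatedly. König's lemma gives an infinite sequence of bad points $P_n$, each a quadratic transform of the preceding one. By [1], $V=\bigcup\mathcal O_{P_n}$ is a valuation ring of $K$, and its residue field is algebraic over $\mathbb F_p$.

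If $V$ has rank $1$, then $f$ is a reduced norm over the henselization $K_V^h$ by Lemma 2.9. Otherwise $V$ is contained in a discrete valuation ring whose residue field is either $p$-adic or global of characteristic $p$. By Lemma 1.2(c) or Lemma 2.6, $f$ is a reduced norm over the corresponding completion. By density it is one over the corresponding henselization, which is contained in $K_V^h$. In both cases, since $V^h=\varinjlim\mathcal O_{P_n}^h$, the element $f$ is a reduced norm over some $F_{P_n}$. This is a contradiction.

So there are a model and a finite set of closed points $P$, with complementary components $U$, such that $f=\operatorname{Nrd}a_P=\operatorname{Nrd}a_U$ for some $a_P\in GL_2(A\otimes F_P)$ and $a_U\in GL_2(A\otimes F_U)$. Each $F_\wp$ is a field as in Lemma 2.7. Hence $a_P^{-1}a_U$ is a product of elementary matrices over $F_\wp$.

We now use a factorization theorem of Gille and Parimala [10, Proposition 3.6, applied as in the proof of Theorem 4.4]. For an isotropic, simply connected, absolutely almost simple group, it states that any family of elements of the Kneser-Tits subgroups over the fields $F_\wp$ can be written simultaneously as $g_Pg_U^{-1}$, with $g_P$ and $g_U$ points of the group over $F_P$ and $F_U$. Applied to $SL_2(A)$, it gives $a_Pg_P=a_Ug_U$ at every branch. Since $K$ is the inverse limit of the fields of patching, these matrices define an element of $GL_2(A)$ of reduced norm $f$. ∎

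Theorem 0.5 follows from Theorems 2.5 and 2.10.

### Zero-cycles.

Let $k$ be a number field again, and let $\alpha=[A]$. Let $\mathbb I$ be the idele group of $k$ and $\mathbb I^0$ the subgroup annihilated by $\Delta$. Put $\mathbb N=\mathbb I\cap\prod N_v$ and $\mathbb M=\mathbb I\cap\prod M_v$. The inclusion $N_v\subset M_v$ follows from (2).

If $KE$ splits $\alpha$, then $\mathbb N$ contains the norms of the ideles of $E$. So $\mathbb I/k^*\mathbb N$ and $\mathbb I/k^*\mathbb M$ are finite, and by class field theory they are dual to $\Xi$ and $\Xi_0$. The formula $\langle\operatorname{cor}\chi_i,c\rangle=\langle\chi_i,c\rangle$, valid for local elements as well as for ideles, gives $\Delta\subset\Xi_0$.

**Theorem 2.11.** *There are canonical isomorphisms*

$$\text{Ш}\,CH_0(X/C)=\mathbb I^0/k^*\mathbb N,\qquad\text{Ш}^1(T)=\mathbb I^0/k^*\mathbb M,$$

*under which $\Phi$ corresponds to the projection. Moreover, $CH_0(X/C)$ is finite.*

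*Proof.* By Lemma 1.4, an element of $\text{Ш}\,CH_0(X/C)$ is represented by some $f\in K_{\rm dn}^*$ such that, for every $v$,

$$f\in c_v\operatorname{Nrd}A_v^*\quad\text{with }c_v\in k_v^*.\tag{6}$$

By (K1) and Theorem 2.10, we may take $c_v=1$ for almost all $v$. The class of $c=(c_v)$ in $\mathbb I/k^*\mathbb N$ depends only on the class of $f$. The residue of $f\cup\alpha$ at $P_i$ is an element of $\operatorname{Br}k_i$ with local components $\pm(\chi_i,c_v)$, so $c\in\mathbb I^0$ by the reciprocity law. We obtain a homomorphism $\text{Ш}\,CH_0(X/C)\to\mathbb I^0/k^*\mathbb N$. It is injective by Theorem 2.5.

To prove surjectivity, let $c\in\mathbb I^0$. We use Lemmas 2.1 and 2.2 with $\gamma=\alpha$. If $\alpha$ is unramified, we add one auxiliary point $P_i\in U$ with $\chi_i=0$. Let $J\subset R$ be the ideal of the points $P_i$.

Since $\langle\chi_i,c\rangle=0$, there are $b_i\in k_i^*$ and ideles $m_i$ of $L_i$ with $b_i=c\,N_{L_i/k_i}(m_i)$. After multiplying $m_i$ by an element of $L_i^*$, we may assume that it is positive at all real places. By (2), at each point of $C_v$ above $P_i$, every unit with residue $b_i/c_v$ is then a reduced norm over the completion. Choose $f_0\in R$ with $f_0(P_i)=b_i$ for all $i$.

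We claim that for every $v$ there is a function

$$f_v\in(f_0+JR_v)\cap c_v\operatorname{Nrd}A_v^*$$

without zeros in $Z_v$. Let $\Lambda$ be a maximal $R_v$-order in $A_v$. Choose $a\in\Lambda$ whose reduced norm takes the value $b_i/c_v$ at the points above each $P_i$. Let $W\subset J\Lambda$ be a finite-dimensional $k_v$-subspace which generates $J\Lambda$ as a module.

Away from the $P_i$, the order $\Lambda$ is Azumaya and $(y,x)\mapsto(a+y)(x)$ is a smooth map to its total space. The equation $\operatorname{Nrd}=0$ defines a reduced hypersurface in that space. So, for general $y\in W$, the zeros of $\operatorname{Nrd}(a+y)$ in $U_v$ are simple. By (2), a simple zero of a reduced norm at an unramified point is not in $Z_v$. Thus $f_v=c_v\operatorname{Nrd}(a+y)$ has the required properties. By Lemma 2.2(a), $1/f_v$ is bounded on $Z_v$.

Let $e_1,\dots,e_r$ generate $J$. Take $S$ so large that the following hold for $v\notin S$:

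- $\varepsilon_v=1$ and $c_v\in N_v$;
- $f_0\in\operatorname{Nrd}A_v^*$, which is possible by (K1) and Theorem 2.10;
- $|f_0|=1$ and $|e_j|<1$ on $Z_v$, which is possible by Lemma 2.2(b).

By Lemma 2.2(c), there is $f=f_0+\sum y_je_j$, with $y_j\in R$, such that $|f/f_v-1|<\varepsilon_v$ on $Z_v$ for $v\in S$, and $|f/f_0-1|<1$ on $Z_v$ for $v\notin S$. Note that $f\ne0$, since $f(P_i)=b_i$. Lemma 2.1 shows that $f$ satisfies (6) for every $v$, and Lemma 1.2(a) shows that $f\in K_{\rm dn}^*$. This proves the first isomorphism.

For the second isomorphism we use (3). An element of $\text{Ш}(H)$ is represented by a family $(b_i)$ such that, for every $v$, all the $b_i$ are congruent modulo local norms to a single $c_v\in k_v^*$. We may take $c_v=1$ for almost all $v$. As above, this defines a map $\text{Ш}(H)\to\mathbb I^0/k^*\mathbb M$. It is injective by Hasse's norm theorem and surjective by the construction of the $b_i$ above. Compatibility with $\Phi$ is clear from the definitions.

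It remains to prove finiteness. The group $CH_0(X_v/C_v)$ is zero for almost all $v$, by [30, §2]. For any $v$, consider the map from $(K_v)^*_{\rm dn}/\operatorname{Nrd}A_v^*$ to the finite group $\prod_i(k_i\otimes k_v)^*/N(L_i\otimes k_v)^*$. Let $n$ be the index of $A$. By Theorem 2.10, the kernel of this map embeds in the subgroup of $H^3(K_v)[n]$ of classes unramified on $C_v$. That subgroup is a quotient of the finite group $H^3(C_v,\mu_n^{\otimes2})$. So every $CH_0(X_v/C_v)$ is finite. Since $\text{Ш}\,CH_0(X/C)$ is finite, so is $CH_0(X/C)$. ∎

Dualizing gives Theorem 0.1; the finite generation of $CH_0(X)$ follows from the Mordell-Weil theorem.

*Proof of Corollary 0.2.* We must show that each $\psi\in\Xi$ vanishes on every $M_v$.

Suppose first that $v$ is finite and the Jacobian has potentially good reduction at $v$. The dual graph of the closed fiber of a strict normal crossings model is then a tree. By (K2), a class in $H^3(K_v)$ which is unramified on $C_v$ is zero. For $c\in M_v$ the class $c\cup\alpha$ is unramified on $C_v$, so $c\in N_v$ by Theorem 2.10. Thus $M_v=N_v$.

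In particular, $\psi$ vanishes on $M_u$ for almost all places $u$. If $u$ has trivial decomposition group in $G$, then $M_u=k_u^*$. By Chebotarev's theorem, $\psi$ is therefore a character of $G$.

Now $M_v$ is the common kernel of the characters $\operatorname{cor}_{k_{i,w}/k_v}\chi_{i,w}$, for $i\in I$ and $w\mid v$. These are characters of the decomposition group $G_v$, and they depend only on $G_v$ as a subgroup of $G$. So whether $\psi$ vanishes on $M_v$ depends only on this subgroup. If $G_v$ is cyclic, it is a decomposition group at infinitely many places $u$, and hence $\psi$ vanishes on $M_v$. This covers the remaining finite places and all the archimedean ones. ∎

*Proof of Corollary 0.3.* For $C=\mathbb P_k^1$ we have $CH_0(X/C)=A_0(X)$, and Corollary 0.2 identifies the kernel of the localization map with $\text{Ш}^1(T)$. By [30, Théorème 1.4 and Remarques 1.1(ii)], the complex

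$$\widehat{A_0(X)}\to\prod_v\widehat{A_0(X_v)}\to\operatorname{Hom}(\operatorname{Br}X,\mathbb Q/\mathbb Z)$$

is exact, where $\widehat B=\varprojlim B/n$. By Theorem 2.11 and its proof, the groups $A_0(X)$ and $A_0(X_v)$ are finite and almost all of the latter vanish, so the completions can be omitted. Finally, $\operatorname{Br}X/\operatorname{Br}k=H^1(k,\operatorname{NS}\overline X)$. ∎
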